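# A bounded-curvature isometric immersion of the hyperbolic plane in ℝ³, and the bending energy gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^{1,1}$ isometric immersion of the whole hyperbolic plane into $\mathbb R^3$ with bounded principal curvatures. We then show that on a hyperbolic disc of radius $R$ the least bending energy has order $e^R$ among $W^{2,2}$ isometric immersions, but order $e^{2R}$ among $C^2$ ones. This proves the energy gap conjecture for large hyperbolic discs. For arbitrary negatively curved metrics, we strengthen the non-density theorem of Derfner, Kupferman and Maor from strong to weak convergence.

## 1. Introduction

The bending energy of an isometric immersion $f$ of a surface into $\mathbb R^3$ is $E(f;\Omega)=\int_\Omega|\mathrm{II}|^2\,dA$. We write $B_R$ for the disc of radius $R$ about a point $o\in\mathbb H^2$, and $|\Omega|$ for area.

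### Previous results

There is no $C^2$ isometric immersion $\mathbb H^2\to\mathbb R^3$ (Hilbert [H], Efimov [E]), but there are $C^1$ ones (Nash–Kuiper [K]). Rozendorn [R] constructed complete, weakly irregular surfaces with $K\le -1$, without prescribing the metric. Immersions of class $C^{1,1}$ or $W^{2,p}$ are known for various negatively curved metrics on strips; see [L].

Gemmer and Venkataramani [GV] and Shearman and Venkataramani [SV] studied $C^{1,1}$ immersions of $B_R$ with branch points. They gave numerical and heuristic evidence that the maximal curvature grows exponentially in $R$ for smooth immersions, and [SV] gave evidence that branching reduces it to $e^{c\sqrt R}$.

Derfner, Kupferman and Maor [DKM] treat $W^{2,2}$ isometric immersions of any smooth metric with $K<0$. Their main theorem says that the Gauss map has an index at every point, that the *branch points* (index $\ne-1$) are discrete, and that a branched immersion is not a strong $W^{2,2}$ limit of $C^2$ isometric immersions. They also state the *energy gap conjecture*: for sufficiently large surfaces,
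$$\inf_{W^{2,2}}E<\inf_{C^2}E,\tag{1}$$
where the infima are over isometric immersions. They describe this as "widely open even in the constant curvature case".

### New results

**Theorem A.** There is a $C^{1,1}$ isometric immersion $F:\mathbb H^2\to\mathbb R^3$, smooth outside a locally finite union of arcs, whose principal curvatures satisfy $1/29<|\kappa_i|<29$ almost everywhere.

Thus Hilbert's theorem fails in $C^{1,1}$, and the curvature of branched immersions of $B_R$ need not grow at all.

**Theorem B.** There are absolute constants $c,C>0$ such that for every $R\ge4$:

1. $2|B_R|\le\inf_{W^{2,2}}E(\cdot\,;B_R)\le842\,|B_R|$.
2. Every $C^2$ isometric immersion of $B_R$ satisfies $\int_{B_4}|\mathrm{II}|\,dA\ge ce^R$.
3. Some smooth isometric immersion of $B_R$ has $\sup|\mathrm{II}|\le Ce^R$ and $E\le Ce^{2R}$.

By Cauchy–Schwarz, it follows that
$$\inf_{W^{2,2}}E(\cdot\,;B_R)\asymp e^R,\qquad \inf_{C^2}E(\cdot\,;B_R)\asymp e^{2R}.$$
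So (1) holds on all sufficiently large hyperbolic discs, with the sharp order on both sides.

For a $W^{2,2}_{\rm loc}$ isometric immersion $f$ with $K<0$ and Gauss map $N$, define the branching measure $\mathcal B(f)=\sum_p(-\operatorname{ind}_pN-1)\,\delta_p$.

**Theorem C.** Let $(M,g)$ be a smooth surface with $K<0$. Let $f_n$ be $W^{2,2}_{\rm loc}$ isometric immersions with locally uniformly bounded energy, and suppose $f_n\to f$ in $L^1_{\rm loc}$. Then $f$ is a $W^{2,2}_{\rm loc}$ isometric immersion, the Gauss maps converge locally uniformly, and $\mathcal B(f_n)\to\mathcal B(f)$ vaguely.

In particular, if $C^2$ isometric immersions converge in $L^1_{\rm loc}$ to a branched one, their energy tends to infinity in every neighbourhood of every branch point.

We do not settle the other question posed in [DKM], whether every unbranched $W^{2,2}$ isometric immersion is a limit of $C^2$ ones.

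## 2. Proof of Theorem A

We tile $\mathbb H^2$ by Chebyshev nets, which become the asymptotic nets of $F$. The angle of a net grows with the area swept out, and we reduce it by inserting branch points. The insertion is a form of the surgery in [SV]. The new ingredient is a bookkeeping scheme that keeps all angles in a fixed interval through infinitely many insertions.

### 2.1. Arms and cells

Write the metric as $dt^2+e^{2t}dx^2$, oriented by $dt\wedge dx$, with $o=(0,0)$. We call $t$ the *height*. The unit vector with *angle* $\alpha$ is
$$\mathbf e(\alpha)=\cos\alpha\,\partial_t+e^{-t}\sin\alpha\,\partial_x .$$
Along a curve with velocity $\mathbf e(\beta)$, the field $\mathbf e(\alpha)$ is parallel exactly when $\alpha'=-\sin\beta$. Put
$$\delta=\pi/45,\qquad \Theta=21\delta<\pi/2,\qquad \mu=\cos\Theta>0 .$$
Checking signs at $\theta=\pm\Theta$ gives the following fact.

$(*)$ *An equation $\theta'=-\sin(\theta+\psi(s))$ with $|\psi|\le\Theta$ preserves the condition $|\theta|\le\Theta$ in forward time.*

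A **left arm** consists of:

- a piecewise smooth curve $P:[0,\ell]\to\{t\ge0\}$ with velocity $\mathbf e(\beta)$, where $\ell\geq 0$;
- a parallel field $\mathbf e(\alpha)$ along $P$;
- a finite set of *marks* in $(0,\ell]$;
- a continuous, piecewise smooth function $m$ with $m(0)=0$ and $0\le m'(s)\le t(P(s))/\mu$.

Its *reserve* is the right-continuous function
$$r(s)=m(s)-2\delta\cdot\#\{\text{marks in }(0,s]\}.$$
We require
$$|\alpha|,|\beta|\le\Theta,\qquad 0\le r\le10\delta,\qquad \delta+r\le\beta-\alpha\le11\delta+r .\tag{2}$$
Conditions involving $\beta$ or $m'$ are imposed outside a finite set, so they are void if $\ell=0$.

The *root* of the arm is $P(0)$. Its *ray* $\rho_P$ is the geodesic ray from the root in direction $\mathbf e(\alpha(0))$. Along both $P$ and $\rho_P$, the height increases at rate at least $\mu$.

A **right arm** is the mirror image of a left arm under $x\mapsto-x$, which changes the sign of all angles.

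A **cell** $(P,Q,\sigma)$ consists of a left arm $P$, a right arm $Q$ with the same final point, and a sign $\sigma=\pm1$, such that
$$\alpha_Q-\alpha_P=\delta+r_P+r_Q\quad\text{at the final point.}\tag{3}$$
One should picture the region still to be tiled as bounded by $\rho_P$, $P$, $Q$ and $\rho_Q$.

We define two operations on the left arm of a cell. The operations on the right arm are their mirror images.

### 2.2. Pushing

Let $P$ have length $\ell$. On $[0,\infty)\times[0,\ell]$, solve
$$\alpha_v=-\sin\beta,\qquad \beta_u=-\sin\alpha,\tag{4}$$
with $\beta(0,v)=\beta_P(v)$ and with $\alpha(u,0)$ equal to the angle of $\rho_P'(u)$. Picard iteration solves this Goursat problem globally, successively on the finitely many closed strips on which $\beta_P$ is smooth. The solution is smooth on each strip, $\alpha$ and $\alpha_u$ are continuous across the strips, and $\alpha(0,\cdot)=\alpha_P$.

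The equations
$$X_u=\mathbf e(\alpha),\qquad X_v=\mathbf e(\beta)$$
are compatible. Indeed, both mixed derivatives of $t$ equal $\sin\alpha\sin\beta$, and both mixed derivatives of $x$ equal $-e^{-t}\sin(\alpha+\beta)$. We obtain a map $X$ with $X(0,\cdot)=P$ and $X(\cdot,0)=\rho_P$. By (4),
$$\nabla_vX_u=\nabla_uX_v=0.\tag{5}$$

Put $\varphi=\beta-\alpha$. The function $\varphi_u=-\sin\alpha-\alpha_u$ is continuous, vanishes at $v=0$, and has $v$-derivative $\sin\varphi$. Hence
$$\varphi(u,v)=\varphi(0,v)+W(u,v),\qquad W(u,v)=\int_0^u\!\!\int_0^v\sin\varphi .\tag{6}$$
If $\ell=0$, we simply take $X(\cdot,0)=\rho_P$ and $W=0$.

Let $T^*\in[0,\infty]$ be the first time $u$ at which $\sup_v\,(r_P(v)+W(u,v))=10\delta$. For $u\le T^*$ we have
$$\delta\le\varphi\le\Theta,\qquad |\alpha|,|\beta|\le\Theta .\tag{7}$$
The upper bound on $\varphi$ follows from (2) and (6). As long as $\varphi$ stays positive we have $W\ge0$, hence $\varphi\ge\delta$. Since $|\varphi_u|\le\ell$, the lower bound persists up to $T^*$. The bounds on $\alpha$ and $\beta$ then follow from $(*)$.

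**Pushing $P$ for a finite time $T\le T^*$** produces the following cell, with the same sign.

- The left arm is $X(T,\cdot)$, with the field $X_u$, the same marks, and the function $m_P+W(T,\cdot)$.
- The right arm is $Q$ followed by $X(\cdot,\ell)|_{[0,T]}$. Its field is extended by parallel transport, $m_Q$ is extended by a constant, and no marks are added.

The left arm satisfies (2) by (6) and (7). The bound on $m'$ persists because $0\le W_v\le T$ while heights have risen by at least $\mu T$.

On the new part of the right arm, the angle $\tilde\alpha$ of the field satisfies $\tilde\alpha'=-\sin\alpha(u,\ell)$. So $\tilde\alpha-\alpha(\cdot,\ell)$ has derivative $W_u(\cdot,\ell)$, and (3) gives
$$\tilde\alpha(u)-\alpha(u,\ell)=\delta+r_Q(\text{end})+\big[r_P(\ell)+W(u,\ell)\big].$$
The bracket lies in $[0,10\delta]$. Together with $(*)$, this proves the mirror image of (2). Taking $u=T$ proves (3).

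If $T,\ell>0$, we call $X([0,T]\times[0,\ell])$ a **tile**. The map $X$ is an orientation-preserving embedding of this rectangle. Indeed, $t$ increases strictly in both variables, so its level sets are connected. Along them $x$ is strictly monotone, because the Jacobian is $e^{-t}\sin\varphi>0$.

### 2.3. Splitting

Suppose that $P$ has at most three marks and $\sup r_P=10\delta$. The intervals $[r_P(s),r_P(s)+2\delta]$, with $s$ a mark, have total length at most $6\delta$. Choose $\lambda\in[2\delta,9\delta]$ outside all of them.

The reserve starts at $0$, is nondecreasing between marks, and cannot jump across $\lambda$. So there is an unmarked $s_0\in(0,\ell)$ with
$$r_P(s_0)=\lambda,\qquad r_P\le\lambda\ \text{ on }[0,s_0],\qquad r_P\ge\lambda\ \text{ on }[s_0,\ell].$$
Put $q=P(s_0)$ and $\theta=\alpha_P(s_0)+\lambda$, and define:

- $P_1=P|_{[0,s_0]}$, with an extra mark at $s_0$;
- $P_2=P|_{[s_0,\ell]}$, with field angle $\alpha_P+\lambda$, the inherited marks, and the function $m_P-m_P(s_0)$, so that its reserve is $r_P-\lambda$;
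- $[\psi]$, the arm of length zero at $q$ with field angle $\psi$.

**Splitting** replaces $(P,Q,\sigma)$ by the three cells
$$(P_1,[\theta-\delta],\sigma),\qquad([\theta-\delta],[\theta],-\sigma),\qquad(P_2,Q,\sigma).$$
Conditions (2) hold. For the angle bounds, note that $\alpha_P+\lambda\le\beta_P$ on $[s_0,\ell]$. In the first cell, (3) reads $\lambda-\delta=\delta+(\lambda-2\delta)$. In the second it is immediate. In the third, both sides have decreased by $\lambda$.

The reserves of $P_1$ and $P_2$ are at most $9\delta$. Moreover $2\delta\le m_P(s_0)\le s_0\,t(q)/\mu$ and $t(q)-t(P(0))\ge\mu s_0$. Therefore
$$t(q)^2\ge t(P(0))^2+2\delta\mu^2 .\tag{8}$$

### 2.4. Iteration

Consider a cell whose arms have at most two marks each. Let $\ell$ be the length of its left arm. A **left round** of duration $T\ge1$ is the following procedure. Push the left arm, split whenever the supremum of its reserve equals $10\delta$, and continue in this way with the left arms of all resulting cells until the total time is $T$.

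During the round, each left arm of positive length corresponds to a subinterval of $[0,\ell]$. Its marks are some of the original marks and possibly its own final point. So it has at most three marks, and splitting is always possible. Right arms gain no marks.

Reserves grow at rate at most $\ell$. After a split, at least time $\delta/\ell$ therefore passes before one of the resulting cells splits. So a round involves only finitely many operations.

At the end of the round, each left arm has $m'\ge T\sin\delta$ and $m\le16\delta$. Its length is thus at most $16\delta/(T\sin\delta)$. We choose $T$ so large that no left arm contains both original marks. Then *all arms again have at most two marks.*

Start with the cell $([0],[\delta],+1)$ at $o$. Apply a left round to every cell, then a right round to every cell, and so on. Let $h_k$ be the least height of a root after $k$ rounds.

At the end of a left round, each root is the root of a previously existing right arm, or has been pushed for time at least $1$, or originates at a splitting point. In the last two cases its squared height is at least $h_k^2+2\delta\mu^2$, where $h_k$ refers to the start of the round; here we use (8) and $2\delta<1$. The next round moves the remaining roots. Hence
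$$h_{k+2}^2\ge h_k^2+2\delta\mu^2,$$
and $h_k\to\infty$. All arms and rays present after round $k$, and all later tiles, lie in $\{t\ge h_k\}$. In particular, the family of tiles is locally finite.

### 2.5. The tiles fit together

In a cell $\mathcal C=(P,Q,\sigma)$, give $\rho_P$ and $Q$ the *colour* $\sigma$, and give $P$ and $\rho_Q$ the colour $-\sigma$. In a push, the $v$-curves receive the colour of the pushed arm and the $u$-curves receive the opposite colour. Define the 1-current
$$\partial\mathcal C=\rho_P-P+Q-\rho_Q .$$

For a left push,
$$\partial\mathcal C_{\rm old}-\partial\mathcal C_{\rm new}=X(\cdot,0)+X(T,\cdot)-X(\cdot,\ell)-X(0,\cdot).$$
This is the oriented boundary of the tile, and it is zero for a degenerate push. By reflection, the same conclusion holds for a right push. In a split, $\partial\mathcal C$ is the sum of the three new boundaries, since each new ray occurs twice, with opposite signs and the same colour. All these identities hold *for each colour separately*.

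Let $\rho_j$ be the ray from $o$ with angle $j\delta$. Sum over all operations and use $h_k\to\infty$. The boundaries of the tiles add up to $\rho_0-\rho_1$, where $\rho_0$ has colour $+1$ and $\rho_1$ has colour $-1$.

By Stokes' theorem, the sum of the indicator functions of the tiles has the same distributional derivative as the indicator of the sector between $\rho_0$ and $\rho_1$. Both functions vanish for $t<0$, so they agree almost everywhere. Thus the tiles cover the sector and have disjoint interiors.

Rotate this tiling about $o$ by $j\delta$ for $j=0,\dots,89$, multiplying the colours by $(-1)^j$. Since $90$ is even, we obtain a locally finite tiling of $\mathbb H^2$ in which *the oriented edges of each colour sum to zero*. Subdividing along finitely many $u$-curves in each tile, we may assume that each $X$ is smooth on its closed rectangle.

### 2.6. The immersion

Let $J$ be rotation by $\pi/2$. On a tile whose $u$-curves have colour $\epsilon$, define
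$$SX_u=\epsilon JX_u,\qquad SX_v=-\epsilon JX_v .$$
Then $S$ is symmetric and $\det S=-1$. Its eigenvalues have absolute values $\tan(\varphi/2)$ and $\cot(\varphi/2)$. By (7) and $\cot(\pi/90)<29$, these lie in $(1/29,29)$. By (5), the Codazzi equation $\nabla_u(SX_v)=\nabla_v(SX_u)$ holds on each tile.

Let $Z$ be a smooth, compactly supported vector field. On an edge of colour $\epsilon$, the 1-form $\langle Z,S\,\cdot\rangle$ restricts to $\epsilon\langle Z,J\,\cdot\rangle$. Stokes' theorem and §2.5 give
$$\int_{\mathbb H^2}\langle\nabla Z\wedge S\rangle=\sum_{\text{tiles}}\ \sum_{\text{edges}}\epsilon\int_{\text{edge}}\langle Z,J\,\cdot\rangle=0 .$$
So the Codazzi equation holds on all of $\mathbb H^2$ in the sense of distributions.

We now apply S. Mardare's theorem [M]: on a simply connected planar domain, a $W^{1,\infty}_{\rm loc}$ metric and an $L^\infty_{\rm loc}$ symmetric form that satisfy the Gauss–Codazzi equations distributionally are the fundamental forms of a $W^{2,\infty}_{\rm loc}$ immersion. This gives an isometric immersion $F$ with shape operator $S$. It is smooth inside the tiles, and $|\nabla dF|=|S|$ is bounded. ∎

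Part 1 of Theorem B follows by restricting $F$ to $B_R$, since $|\mathrm{II}|^2\ge2|K|=2$ for every isometric immersion.

## 3. The lower bound for $C^2$ immersions

We prove part 2 of Theorem B. Since $|\mathrm{II}|\ge\sqrt2$, we may assume that $R$ is large. Put $\Lambda=\sqrt R$ and $\eta=e^{-R/3}$. All constants are absolute.

### 3.1. Asymptotic flows

We use the theorem of Hartman and Wintner [HW] (see also [DS, §1]). A $C^2$ surface with $K=-1$ has local $C^1$ asymptotic coordinates in which $|f_u|=|f_v|=1$ and $f_{uv}=f_{vu}$ exists and is continuous. It follows that $f_{uv}$ is normal, so each coordinate field is parallel along the other family of coordinate curves.

On the simply connected disc $B_R$ we therefore have continuous unit asymptotic fields $U,V$, making an angle $\varphi\in(0,\pi)$, which are locally coordinate fields. Their flows commute and preserve the measure
$$d\nu=du\,dv=dA/\sin\varphi .$$
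The joint flow $\Phi_{u,v}(p)$ is defined for $|u|+|v|<R_p:=R-d(o,p)$. Since $|\mathrm{II}|^2=4/\sin^2\varphi-2\ge1/\sin^2\varphi$, it suffices to prove
$$\nu(B_4)\ge ce^R.\tag{9}$$

Put $\varphi_p(u,v)=\varphi(\Phi_{u,v}p)$. Computing the holonomy around a coordinate rectangle gives Hazzidakis' formula: the integral of $\sin\varphi_p$ over the rectangle is the alternating sum of $\varphi_p$ at its corners. For $0\le a,b<R_p/2$, set
$$G_p(a,b)=\int_{-a}^a\!\int_{-b}^b\sin\varphi_p\,dv\,du .$$
We have $\partial_a\partial_bG_p=\sum\sin\varphi_p(\pm a,\pm b)$. Hazzidakis' formula and the subadditivity of $|\sin|$ give
$$0\le G_p<2\pi,\qquad |\sin G_p|\le\partial_a\partial_bG_p\le4 .\tag{10}$$

### 3.2. Coordinate rectangles have small area

**Lemma 1.** For $p\in B_{2\Lambda}$ and $1\le b_1\le3\Lambda$,
$$\int_0^{3\Lambda}e^{-a-b_1}\big(G_p(a,b_1)+G_p(b_1,a)\big)\,da\le C\Lambda e^{-R_p}.$$

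*Proof.* Write $G=G_p$ and $L=R_p/2-D$, where $D$ is a large absolute constant. We first show that $G(L,L)\le1$.

By (10), some $b_0\in(L,R_p/2)$ satisfies $\int_0^L|\sin G(a,b_0)|\,da\le7/D$. So the set $I$ of $a\in[0,L]$ with $\operatorname{dist}(G(a,b_0),\pi\mathbb Z)>1/16$ has measure at most $C/D$. Outside $I$, the monotone $C^1$ function $G(\cdot,b_0)$ takes values in a set of measure at most $1/4$. Hence $G_{ab}$ has integral at most $1/4$ over $([0,L]\setminus I)\times[0,L]$. Exchanging the variables gives a similar set $I'$. For large $D$,
$$G(L,L)\le\tfrac12+4|I||I'|\le1 .$$

Next we use Riemann's function $k(\xi)=\sum_{n\ge0}\xi^n/(n!)^2=I_0(2\sqrt\xi)$. On $[0,L]\times[b_1,L]$, define
$$y(a,b)=\int_0^ak\big((a-s)(b-b_1)\big)\,G_a(s,b_1)\,ds .$$
Then $y_{ab}=y$, $y(0,b)=0$, $y(a,b_1)=G(a,b_1)$, and $y,y_a,y_b\ge0$.

We claim that $y(L,L)<2$. Otherwise, choose $a_1\le L$ with $y(a_1,L)=2$. On $[0,a_1]\times[b_1,L]$, the function $z=y-y^3/12$ takes values in $[0,4/3]$, and
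$$z_{ab}\le y-\frac{y^3}4=z-\frac{y^3}6\le z-\frac{z^3}6\le\sin z .$$
Also $z(0,b)=0$ and $z(a,b_1)\le G(a,b_1)$. Sine is increasing and 1-Lipschitz on $[0,4/3]$, so (10) yields
$$(z-G)_+(a,b)\le\int_0^a\!\!\int_{b_1}^b(z-G)_+ .$$
Iterating this gives $z\le G\le1$, which contradicts $z(a_1,L)=4/3$.

Integration by parts now gives
$$2>y(L,L)\ge\int_0^L(L-b_1)\,k'\big((L-a)(L-b_1)\big)\,G(a,b_1)\,da .$$
The standard Bessel asymptotics give $k'(\xi)\ge c\,\xi^{-3/4}e^{2\sqrt\xi}$ for $\xi\ge1$. For $a,b_1\le3\Lambda$ we have $2\sqrt{(L-a)(L-b_1)}\ge R_p-a-b_1-C$. On this range the kernel is therefore at least $c\Lambda^{-1}e^{R_p-a-b_1}$. This bounds the first term of the lemma, and the second is symmetric. ∎

By monotonicity of $G_p$, Lemma 1 implies
$$G_p(2\Lambda,2\Lambda)\le\varepsilon:=e^{-R/2}\qquad(p\in B_{2\Lambda}).\tag{11}$$

### 3.3. Asymptotic curves follow geodesics

**Lemma 2.** For each $p\in B_{2\Lambda}$ there is a unit-speed geodesic $\gamma_p$ with $\gamma_p(0)=p$ and the following properties. For arclength $|s|\le2\Lambda$, both asymptotic curves through $p$ stay within $\eta$ of the image of $\gamma_p$. One of them, denoted $\ell_p$, satisfies $d(\ell_p(s),\gamma_p(s))\le\eta$.

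*Proof.* Let $I=[-2\Lambda,2\Lambda]$. Relative to the parallel transport of $U(p)$, the velocities of the two curves have angles
$$\alpha(u)=\varphi_p(0,0)-\varphi_p(u,0),\qquad \beta(v)=\varphi_p(0,v).$$
Hazzidakis' formula and (11) give $|\varphi_p(u,v)-\beta(v)+\alpha(u)|\le\varepsilon$ on $I^2$. Thus
$$\operatorname{osc}_I\alpha+\operatorname{osc}_I\beta\le\pi+2\varepsilon,\qquad\iint_{I^2}|\sin(\beta-\alpha)|\le C\Lambda^2\varepsilon .$$
By symmetry, assume $\operatorname{osc}_I\alpha\le2$. Choose a value $\alpha_0$ of $\alpha$ with $\int_I|\sin(\beta-\alpha_0)|\,dv\le C\Lambda\varepsilon$. Subadditivity of $|\sin|$ and averaging over $v$ give $\int_I|\sin(\alpha-\alpha_0)|\,du\le C\Lambda\varepsilon$. Since $|\alpha-\alpha_0|\le2$, also $\int_I|\alpha-\alpha_0|\,du\le C\Lambda\varepsilon$.

Let $\gamma_p$ have initial angle $\alpha_0$. In parallel frames that start with $\gamma_p'(0)$, the two velocities are within $C\Lambda\varepsilon$ in $L^1(I)$ of $(1,0)$ and $(\cos(\beta-\alpha_0),0)$, respectively. Curves with these last two velocities move along $\gamma_p$.

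In the hyperboloid model, a curve and its parallel frame solve a linear ODE whose coefficients are the velocity components. Gronwall's inequality therefore bounds the errors by $C\Lambda\varepsilon e^{C\Lambda}\le\eta$. ∎

We may reverse the orientations of $\gamma_p$ and $\ell_p$ together.

**Lemma 3.** Let $p\in\overline{B_1}$, $|s|\le\Lambda+1$, and $d=d(q,\gamma_p(s))\le1$. For a suitable orientation of $\gamma_q$, the distance between $\gamma_q'(0)$ and $\gamma_p'(s)$ in the unit tangent bundle is at most $C(d+\eta)$.

*Proof.* Suppose this fails for a large $C$. Then the segments $\gamma_p([s-1,s+1])$ and $\gamma_q([-1,1])$ cross near their midpoints at an angle at least $C'\eta$, where $C'\to\infty$ as $C\to\infty$. The corresponding arcs of $\ell_p$ and $\ell_q$ are $\eta$-close to these segments, so they also meet, at a point $z\in B_{2\Lambda}$.

Both are asymptotic arcs through $z$, so by Lemma 2 they lie within $\eta$ of $\gamma_z$. The two segments then lie within $2\eta$ of a single geodesic. Their angle is thus at most an absolute multiple of $\eta$, a contradiction. ∎

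Let $\Sigma_a$ be the set of points joined to $B_2$ by an asymptotic arc of length at most $a$.

**Lemma 4.** $|\Sigma_a|\ge ce^a$ for $1\le a\le\Lambda$.

*Proof.* Since $\Sigma_a\supset B_2$, we may assume that $a$ exceeds a large constant. Divide a unit segment from $o$, perpendicular to $\gamma_o$, by points $p_0=o,\dots,p_n$ with spacing at most $\eta$. By Lemma 3, we can orient the geodesics $\gamma_{p_j}$ so that consecutive initial velocities are within $C\eta$.

The geodesic $\gamma_{p_n}$ passes through $p_n$, which is at distance $1$ from $\gamma_o$. By compactness, either the forward or the backward ideal endpoints of these two geodesics subtend an angle at $o$ of at least an absolute constant $c_0>0$. Reversing all orientations if necessary, assume the forward ones do.

Fix $b\in[a-2,a-1]$. Let $x_j=\gamma_{p_j}(s_j)$, with $0<s_j\le a$, be the forward intersection with $\partial B_b$. Then $d(x_j,x_{j+1})\le Ce^a\eta$, while $x_0$ and $x_n$ subtend an angle at least $c_0/2$. So an arc of $\partial B_b$ of length at least $ce^a$ consists of points $q$ within $Ce^a\eta$ of some $x_j$.

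For such a point $q$, apply Lemma 3 and follow the geodesics backwards. This gives
$$d(\ell_q(-s_j),p_j)\le Ce^{2a}\eta<1,$$
so $q\in\Sigma_a$. Integrating over $b$ proves the lemma. ∎

### 3.4. Proof of (9)

Invariance of $\nu$ gives
$$\int_{B_4}G_p(a,1)\,d\nu(p)=\int_{-a}^a\!\int_{-1}^1|\Phi_{u,v}(B_4)|\,dv\,du .$$
A point of $\Phi_{s,0}(B_2)$ belongs to $\Phi_{u,v}(B_4)$ whenever $|u-s|\le1$ and $|v|\le1$. Together with the symmetric statement, this shows that for $1\le a\le\Lambda$,
$$|\Sigma_a|\le\int_{B_4}\big(G_p(a,1)+G_p(1,a)\big)\,d\nu(p).$$
Multiply by $e^{-a}$ and integrate over $[1,\Lambda]$. Lemmas 4 and 1 yield
$$c(\Lambda-1)\le C\Lambda e^{-R}\,\nu(B_4).$$
This proves (9), and with it part 2 of Theorem B. ∎

## 4. The upper bound for smooth immersions

We prove part 3 of Theorem B using the classical sine-Gordon breather. Choose $0<\omega<k$ with $\omega^2+k^2=1$ and $2\omega k=e^{-R-1}$. With $s=u+v$ and $\tau=u-v$, put
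$$z=\frac{\omega\cosh ks}{k\cos\omega\tau},\qquad w=\log z,\qquad\varphi=4\arctan z .$$
We work on the convex domain $\mathcal D=\{|\omega\tau|<\pi/2,\ z<1\}$. Writing $Y=k^2/\cosh^2ks$, we have
$$w_{ss}=Y,\qquad w_{\tau\tau}=z^2Y,\qquad w_s^2=k^2-Y,\qquad w_\tau^2=z^2Y-\omega^2 .$$
Hence $(1+z^2)(w_{ss}-w_{\tau\tau})=(1-z^2)(1-w_s^2+w_\tau^2)$, which is the equation $\varphi_{uv}=\sin\varphi$. So
$$g=\cos^2\tfrac\varphi2\,ds^2+\sin^2\tfrac\varphi2\,d\tau^2,\qquad\mathrm{II}=2\sin\varphi\,du\,dv$$
are the fundamental forms of a smooth immersion of $\mathcal D$ with $K=-1$.

Let $\psi=\log\sin\frac\varphi2$. Then $d\psi=\cos\frac\varphi2\,dw$, and since $\cot\frac\varphi2\le1/(2z)$,
$$|d\psi|_g^2=w_s^2+\cot^2\tfrac\varphi2\,w_\tau^2\le k^2-Y+Y/4\le1 .$$
At the origin, $\psi=-R-1$. Geodesics of length at most $R$ from the origin therefore stay in the compact set $\{\psi\le-1\}$. The exponential map gives a local isometry $B_R\to\mathcal D$. It is injective, because the developing map $\mathcal D\to\mathbb H^2$ is a left inverse.

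On its image we have $\sin\varphi\ge z\ge\omega/k$, so $|\mathrm{II}|\le2/\sin\varphi\le Ce^R$. Finally, $dA=\frac12\sin\varphi\,ds\,d\tau$, so
$$E\le\int_{|\omega\tau|<\pi/2}\int_{\mathbb R}\frac2z\,ds\,d\tau=\frac{4\pi}{\omega^2}\le Ce^{2R}.$$
This completes the proof of Theorem B. ∎

## 5. Proof of Theorem C

The statement is local, so we fix an orientation. We use the following facts from [DKM, §§2–4]. The Gauss map of a $W^{2,2}_{\rm loc}$ isometric immersion with $K<0$ is continuous, has Jacobian $K$, and satisfies $|dN|=|\nabla df|=|\mathrm{II}|$. Near each point $p$ it is topologically equivalent to $z\mapsto z^d$, with the orientation of the target reversed, where $d=-\operatorname{ind}_pN\ge1$.

In particular, $N$ is open. Continuous open $W^{1,2}$ maps between planar domains send null sets to null sets [MM]. So the area formula gives $|N(\Omega)|\le\int_\Omega|K|\,dA$.

**Convergence of the Gauss maps.** The sequence $f_n$ is bounded in $W^{2,2}_{\rm loc}$, so $df_n\to df$ in $L^2_{\rm loc}$. Hence $f$ is a $W^{2,2}_{\rm loc}$ isometric immersion, and $N_n\to N$ locally in measure.

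About a given point, take a relatively compact coordinate disc $D_\rho$ with $\int_{D_\rho}|K|\,dA<2\pi$. By the Courant–Lebesgue lemma, for each $r<\rho$ there is $r_n\in(r,\rho)$ such that $N_n(\partial D_{r_n})$ lies in a closed spherical cap $\Gamma_n$ of radius $C(\log(\rho/r))^{-1/2}$. The constant does not depend on $n$ or $r$.

Since $N_n$ is open, the boundary of $N_n(D_{r_n})$ lies in $\Gamma_n$. Thus $N_n(D_{r_n})$ either lies in $\Gamma_n$ or contains its complement. For small $r$ the complement has area greater than $2\pi$, so the second case is impossible. The maps $N_n$ are therefore equicontinuous, and $N_n\to N$ locally uniformly.

**Convergence of the branching measures.** We refine the covering argument of [DKM]. Fix $p$. Choose topological coordinates in which $N(z)=z^d$ on a small closed neighbourhood $\overline D=\{|z|\le1\}$ of $p$. For large $n$ we have $|N_n-N|<1/4$ on $\overline D$. Put
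$$D'=\{|z|^d<1/4\},\qquad\Omega_n=\{z\in D:|N_n(z)|<1/2\}.$$
Then $D'\subset\Omega_n\Subset D$, and $N_n$ is a proper branched covering of degree $d$ from $\Omega_n$ onto a disc.

Every component of $\Omega_n$ contains a zero of $N_n$, and all such zeros lie in the connected set $D'$. So $\Omega_n$ is connected. It is simply connected, by the maximum principle for open maps. The Riemann–Hurwitz formula gives
$$\mathcal B(f_n)(\Omega_n)=d-1 .$$
Applied at points with $d=1$, this shows that the branch points of $f_n$ accumulate only at branch points of $f$. Applied at the branch points of $f$, it then gives $\mathcal B(f_n)\to\mathcal B(f)$.

Finally, $C^2$ immersions have $\mathcal B=0$. If they converge to a branched $f$, no subsequence can have bounded energy in a neighbourhood of a branch point. ∎
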